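\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\J}{\mathbb J}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sg}{\mathtt s}
\newcommand{\rr}{\mathtt r}

\title[Invariant tori for the resonant NLS]{Finite and infinite dimensional tori for the resonant non--linear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
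We show that every finite subset of $\Z^d$, generic or not, is the set of tangential sites of a positive measure family of quasi--periodic solutions of the completely resonant cubic NLS on $\T^d$. We also show that these tori are limits of infinite dimensional invariant tori. The dimension $d$ is arbitrary and there are no external parameters.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study small quasi--periodic and almost periodic solutions of
\begin{equation}\label{nls}
\ii u_t-\Delta u=\mathtt k|u|^2u+\partial_{\bar u}G(|u|^2),\qquad u=u(t,\varphi),\quad \varphi\in\T^d,
\end{equation}
where $\mathtt k=\pm1$ and $G$ is real analytic with $G(s)=O(s^3)$. All solutions of the linear equation are periodic and there is no parameter. Resonances can only be avoided by choosing the set $S\subset\Z^d$ of excited modes, the \emph{tangential sites}, and their actions $\xi$.

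For $d=1$ any finite $S$ may be used \cite{KP}. For $d\ge2$ the resonant quartic terms, which correspond to rectangles in $\Z^d$, can move energy between modes \cite{CKSTT}. After the two dimensional results \cite{B1,GXY}, M.~Procesi and C.~Procesi \cite{PP1,PP2} treated all $d$ for \emph{generic} $S$, that is for $S$ outside an explicit algebraic hypersurface. They obtained analytic reducible solutions for a set of $\xi$ of density one at the origin, some of them linearly stable. Non--linearities of higher degree are treated in \cite{PP3} and by Wang \cite{W}, again for generic $S$. Genericity splits the linearized resonant equation into finite blocks. Without it the linear torus need not be invariant even for the resonant part. When it is invariant, the linearized equation may have quasi--periodic coefficients which are not small.

Much less is known about tori of infinite dimension. P\"oschel \cite{Po} constructed some, with external parameters, by adding one mode at a time. Without parameters this was done only recently, and only on the circle: by Bernier, Gr\'ebert and Robert \cite{BGR} for lacunary sets of sites, and by Bernier and Procesi \cite{BP} for arbitrary sets. See \cite{WY,H} for other equations on the circle. For $d\ge2$ the results we know, such as \cite{CWW}, use external parameters, apart from solutions depending on a single space variable.

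Here we remove the genericity assumption and construct infinite dimensional tori in every dimension.

\begin{theorem}\label{main}
Let $S\subset\Z^d$ be any finite set with at least two points, and let $\eta>0$, $\frac12<\beta<1$. There is a box $\mathfrak K\subset(0,\infty)^S$, a product of compact intervals, with the following property. For every small $\e$ there is a compact set $\mathcal O_\e\subset\e^2\mathfrak K$, of relative measure at least $1-\eta$, such that for all $\xi\in\mathcal O_\e$:

i) Equation \eqref{nls} has a quasi--periodic solution with rationally independent frequencies $\omega_j=|j|^2+O(\e^2)$, $j\in S$, whose Fourier coefficients satisfy for all $t$
\begin{equation}\label{shape}
\big|u_j(t)-\sqrt{\xi_j}\,e^{\ii\omega_jt}\big|\le\eta\sqrt{\xi_j}\quad(j\in S),\qquad
\sum_{k\notin S}|u_k(t)|\le\eta\min_j\sqrt{\xi_j}.
\end{equation}

ii) The torus filled by this solution is a limit of invariant tori homeomorphic to $\T^\N$, on which the flow is linear with rationally independent frequencies. The limit is in the Hausdorff distance of the norm $\sum|u_k|e^{|k|/4}$.

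All these solutions are analytic in $\varphi$ and Gevrey of order $1/\beta$ in $t$. If $S$ is generic in the sense of \cite{PP2}, then $\mathfrak K$ may be any box.
\end{theorem}

Thus the good actions have positive lower density at the origin for every $S$, and density one for generic $S$. The orbits in ii) are almost periodic and not quasi--periodic. For general $S$ the box must depend on $\eta$, see Remark \ref{sharp}.

We do not prove reducibility, linear stability or analyticity in time, all of which \cite{PP2} gives for generic $S$. Moreover the sites added to $S$ in ii) are very sparse and are chosen by the proof. The natural final statement is that every subset of $\Z^d$, including $\Z^d$ itself, carries a torus, as in \cite{BP} for $d=1$. We prove this for finite subsets; for general infinite ones it remains open.

The proof rests on three points.

\emph{Dominant modes.} We take $\xi_0\gg\xi_1\gg\dots\gg\xi_n$ and average the modes one after the other. The coupling constants change at each step, but their parity does not, and this keeps the divisors away from zero. Reduction modulo $2$ is used for the generic normal form in \cite{PP1}, and the non--resonance produced by one dominant mode appears in \cite{FGL}.

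\emph{A scheme without reducibility.} We use a Newton scheme of Craig--Wayne--Bourgain type \cite{CW,B1,B2}. The separation of singular sites, the use of Cartan's estimate and the algebraic elimination of parameters come from Bourgain \cite{B2}; our count of singular sites is close to that of Berti and Bolle \cite{BB}. We keep all approximate solutions rational, of polynomial degree in the scale. This replaces estimates on derivatives, which deteriorate as new amplitudes tend to zero.

\emph{Distant sites.} As in \cite{Po,BGR} we add one site at a time. If the new site is far away, conservation of momentum allows the old parameters to control all the new divisors. The twist condition then reduces to one number, which decreases by $1$ at each step and only has to avoid the integers.

\subsubsection*{The plan of the paper}
Part 1 contains the normal form and the functional setting. In Part 2 we estimate the linearized operator. In Part 3 we prove an abstract existence theorem. In Part 4 we apply it once to $S$, and then once for each new site.

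\part{The normal form}

\section{Averaging a dominant mode}

\subsection{The Hamiltonian}
Put $f(s)=-\mathtt ks-G'(s)$ and $\sg=f'(0)=\pm1$, and let $\mathcal F'=f$. Writing $\int$ for the mean value, \eqref{nls} is $\dot u_k=\ii\,\partial\mathcal H/\partial\bar u_k$ with
\[
\mathcal H=\sum|k|^2|u_k|^2+\int\mathcal F(|u|^2).
\]
We work in $\ell^1(\Z^d)$, treat $u,\bar u$ as independent complex variables, and measure a Hamiltonian by the $\ell^1$ norm of its vector field. All Hamiltonians and maps below are real and respect phase rotations, translations and $u_k\mapsto\bar u_k$; we call them \emph{symmetric}. Write $S=\{j_0,\dots,j_n\}$. By Galilean invariance we may assume $j_0=0$.

A quartic monomial which conserves mass, momentum and $\sum|k|^2|u_k|^2$ is either a product of two actions or a \emph{rectangle monomial}, whose four sites are the distinct vertices of a rectangle. Let $\Z_{(2)}$ be the ring of rationals with odd denominator; we call its units odd.

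\begin{definition}
A Hamiltonian in the variables $u_k$, $k\in I\subset\Z^d$, is \emph{odd} if it has the form
\[
Q=\tfrac12\sum_k|u_k|^4+2\sum_{\{k,l\},\,k\ne l}q_{kl}|u_k|^2|u_l|^2+2\sum_Mq_MM ,
\]
where $M$ runs over the rectangle monomials, $q_M=q_{\bar M}$, all coefficients lie in a finite subset of $\Z_{(2)}$, and the $q_{kl}$ are odd.
\end{definition}

The usual Birkhoff step, a symmetric map $u\mapsto u+O(u^3)$, transforms $\mathcal H$ into $\sum|k|^2|u_k|^2+\sg Q_0+O(u^6)$. Here $Q_0$ is the odd Hamiltonian with all coefficients equal to $1$.

\begin{lemma}\label{dom}
Let $Q$ be odd on $I$ and $j\in I$. Write $u_j=\sqrt{\varrho+y}\,e^{\ii\theta}$, $v=(u_k)_{k\ne j}$ and $N=\sum_{k\neq j} q_{jk}|v_k|^2$. There is an odd $Q_+$ on $I\setminus\{j\}$, commuting with $N$, such that the following holds as $\varrho\to\infty$. On any bounded complex set of $(\theta,y,v)$, a symmetric symplectic map ${\rm Id}+O(\varrho^{-1/2})$ transforms $Q$ into
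\[
{\rm const}+\varrho(y+2N)+\tfrac12y^2+2yN+Q_++O(\varrho^{-1/2}).
\]
A diagonal quadratic Hamiltonian commuting with $Q$ is preserved by the map and commutes with $Q_+$.
\end{lemma}

\begin{proof}
Let $h_0=y+2N$. Then
\[
Q={\rm const}+\varrho h_0+\sqrt\varrho\,C_1+\tfrac12y^2+2yN+Q'+O(\varrho^{-1/2}),
\]
where $Q'$ is the restriction of $Q$ to $v$ and $C_1=\sum c_MM$ with $c_M\in2\Z_{(2)}$. Each $M$ is $e^{\pm\ii\theta}$ times three variables at distinct sites. Its frequency under the flow of $h_0$ is $d_M=\pm(1+2(q-q'-q''))$ with $q,q',q''$ odd. Hence $d_M\equiv\pm3$ modulo $4$, and in particular $d_M\ne0$.

We remove $C_1$ with a generating function of size $\varrho^{-1/2}$. Up to $O(\varrho^{-1/2})$ this creates the quartic terms
\[
\pm\tfrac{\ii}2\,c_Mc_{M'}\big(d_{M'}^{-1}-d_M^{-1}\big)\{M,M'\},
\]
one for each unordered pair. Their coefficients lie in $4\Z_{(2)}$. By conservation of momentum boundedly many pairs contribute to a given monomial, so the coefficients take finitely many values. No term $|v_k|^4$ is created, because the sites of $M$ are distinct. The terms containing $e^{\pm2\ii\theta}$ have frequency $\equiv2$ modulo $4$, which is not zero.

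A second generating function, of size $\varrho^{-1}$, removes all quartic terms of non--zero frequency. These frequencies form a finite set. What remains is independent of $\theta$, is odd and commutes with $N$; this is $Q_+$. All the monomials used are monomials of $Q$ or brackets of them, which gives the last statement.
\end{proof}

For $r\in(0,\infty)^{n+1}$ let $\mathcal T_r=\{|v_{j_i}|=r_i,\ v_k=0\text{ for }k\notin S\}$.

\begin{proposition}\label{nf}
Fix $r$. There are a complex neighbourhood $\mathcal U$ of $\mathcal T_r$ and an odd $Q$ on $\Z^d$, whose rectangle monomials contain at most one site of $S$, with the following property. For every $\iota>0$ there are $\varrho_0,\dots,\varrho_n\ge0$ and, for small $\e$, a symmetric map $\Phi$ on $\mathcal U$ which conjugates \eqref{nls}, in the time $\e^2t$, to the Hamiltonian
\begin{equation}\label{model}
\sum\Lambda_k|v_k|^2+\sg Q+P,\qquad \big|\Lambda_k-\e^{-2}|k|^2\big|\le\e^{-2},
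\end{equation}
with $P$ bounded by $\iota$ on $\mathcal U$. Moreover $\Phi=\e\Phi^\flat\circ({\rm Id}+O(\iota))$, where $\Phi^\flat$ adds $\varrho_i$ to the action of $j_i$, and the mass of $\Phi(v)$ is $\e^2(\sum|v_k|^2+\sum\varrho_i)$.
\end{proposition}

\begin{proof}
Make the Birkhoff step and rescale by $\e$. Apply Lemma \ref{dom} successively at $j_0,\dots,j_{n-1}$, set $v_{j_i}=\sqrt{y_i}\,e^{\ii\theta_i}$ for $i<n$, and put $\varrho_n=0$. Each step preserves the large quadratic terms produced earlier, and we collect these in $\Lambda$. The remaining quartic terms form an odd $Q$, independent of the $\varrho_i$, whose rectangle monomials avoid $j_0,\dots,j_{n-1}$. Now choose $\varrho_{n-1},\dots,\varrho_0,\e^{-1}$ large, in this order. Each map is then used on a bounded set fixed by the earlier choices, so all errors are as small as we wish.
\end{proof}

\begin{remark}\label{gen}
For generic $S$ we use two facts from \cite{PP1} and \cite[Theorem 2]{PP2}. First, no rectangle has three vertices in $S$. Second, consider the part of $Q_0$ which is quadratic in the normal variables $v_k$, $k\notin S$. A substitution $v_k=e^{-\ii L(k)\cdot\theta}v_k'$ with $|L(k)|\le d+1$ makes it independent of the tangential angles $\theta$ and block diagonal, with at most $d+1$ sites in each block. In this case we take $Q=Q_0$, $\varrho_i=0$ and $\Lambda_k=\e^{-2}|k|^2$ in \eqref{model}.
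\end{remark}

\section{Functional setting}

\subsection{The lattice equation}
For $\ell\in\Z^n$ put
\[
\pi(\ell)=\sum\ell_ij_i,\qquad |\ell|=\sum|j_i|^2|\ell_i|,\qquad B_N=\{|\ell|\le N\}.
\]
Then $|\pi(\ell)|\le|\ell|$ and $\#B_N\le(2N+1)^n$, whatever the sites are. Let $X_\rho$ be the convolution algebra with norm $\|W\|_\rho=\sum|W_\ell|e^{\rho|\ell|^\beta}$. We identify its elements with functions on $\T^n$. Thus $\|\cdot\|_0$ is the $\ell^1$ norm, while $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $\ell^2$. We write $\check W_\ell=W_{-\ell}$.

Consider a symmetric Hamiltonian with quadratic part $\sum\Lambda_k|v_k|^2$, where $|\Lambda_k-\kappa|k|^2|\le K\kappa$ and $\kappa\ge1$. We look for solutions
\[
v=e^{\ii\mu t}\sum_\ell W_\ell\,e^{\ii(\omega\cdot\ell\,t+\pi(\ell)\cdot\varphi)}
\]
with $W$ real. The equation becomes
\begin{equation}\label{F}
F(W)_\ell:=(\Lambda_{\pi(\ell)}-\mu-\omega\cdot\ell)W_\ell+\cN(W)_\ell=0 .
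\end{equation}
Linearize on perturbations of $(v,\bar v)$ of the form
\[
\sum_\ell(e^{\ii\mu t}h^+_\ell,e^{-\ii\mu t}h^-_\ell)\,e^{\ii((\sigma+\omega\cdot\ell)t+(k+\pi(\ell))\cdot\varphi)} .
\]
This gives real symmetric operators on $\Z^n\times\{\pm\}$,
\[
L(\sigma,k)=D(\sigma,k)+V(W;k),\qquad D_{\ell,\pm}=\Lambda_{\pm(k+\pi(\ell))}-\mu\mp(\sigma+\omega\cdot\ell).
\]
We have $\partial_\sigma L=-\J$, where $\J={\rm diag}(1,-1)$. Translation by $x\in\Z^n$ turns $L(\sigma,k)$ into $L(\sigma+\omega\cdot x,k+\pi(x))$. The operator $L(0,0)$ commutes with $(h^+,h^-)\mapsto(\check h^-,\check h^+)$ and acts as $dF$ on the pairs $(h,\check h)$. Put $\|V\|_\rho=\sum_\nu e^{\rho|\nu|^\beta}\sup_{k,\ell}|V_{\ell+\nu,\ell}|$. We shall always have:
\smallskip

\noindent(M)\quad For $1\le\rho\le2$, the maps $\cN$ and $V$ are holomorphic and bounded by $K$ on a ball $\|W-W^c\|_\rho<4\rr$.
\smallskip

In the original coordinates $\kappa=1$, $\cN(W)=f(W\check W)W$ and $W^c=0$, and $K,\rr$ depend only on $f$.

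For \eqref{model} take $W^c=\sum r_i\delta_{e_i}$, where $e_0=0$ and $e_1,\dots,e_n$ is the basis of $\Z^n$. View $W$ as the $\ell^1(\Z^d)$--valued function $\theta\mapsto(\sum_{\pi(\ell)=k}W_\ell e^{\ii\ell\cdot\theta})_k$, and expand the vector field in Taylor series at $W^c(\theta)\in\mathcal T_r$. The $m$--th term is a multilinear map of norm at most $C^{m+1}$, holomorphic in $\theta$ on a fixed strip. Its Fourier coefficients therefore decay exponentially. This proves (M), with $K,\rr$ independent of $\iota\le 1$, $\varrho_i$ and $\e$. The same argument makes $\Phi$, $d\Phi$ and $d\Phi^{-1}$ act on the lattice spaces, with bounds depending on $\varrho_i$ and $\e$.

\subsection{Columns}
Put $\|g\|_{\rho,x}=\sum_z|g(z)|\exp\big(\rho(|z|^\beta-|x|^\beta)_+\big)$. This norm increases with $\rho$, and
\[
\|Vg\|_{\rho,x}\le\|V\|_\rho\|g\|_{\rho,x},\qquad \|g\|_\rho\le\|g\|_{\rho,x}\|\delta_x\|_\rho .
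\]

\begin{definition}
A \emph{$(\Gamma,\theta)$--column} at $x$ for an operator $\cL$ is a finitely supported $g_x$ with $\|g_x\|_{\rho,x}\le\Gamma$ and $\|\cL g_x-\delta_x\|_{\rho,x}\le\theta$. On $\Z^n\times\{\pm\}$ we mean one for each sign.
\end{definition}

If $g$ is a column of $L(0,0)$, then $g^++\check g^-$ is a column of $dF$. The next lemma is the Neumann series.

\begin{lemma}\label{neu}
Let $\|\cdot\|_w$ be the $\ell^1$ norm with weight $w$. Suppose that $\|\cL g_x-\delta_x\|_w\le w(x)/2$ for all $x\in\Omega$. For $y$ supported in $\Omega$ there is $y'$ with $\|y'\|_w\le2\|y\|_w$ such that $g=\sum_\Omega y'_xg_x$ satisfies $\cL g=y$ on $\Omega$ and $\|\cL g-y\|_w\le\|y\|_w$.
\end{lemma}

\subsection{Rational dependence on the parameters}
Parameters $\lambda$ range in a Borel set $E\subset[0,1]^{n+1}$. A number or a sequence depending on $\lambda$ has \emph{complexity} $B$ if it is supported in $B_B$ and its entries are quotients of polynomials of degree at most $B$, with a common denominator which does not vanish on $E$.

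\begin{lemma}\label{alg}
i) Let $\psi$ be analytic on an interval and satisfy a non--trivial polynomial equation of degree $B$ in $(s,\psi)$. Then $\int_{\psi^{-1}(I)}|\psi'|\,ds\le B|I|$ for every Borel set $I$.

ii) Let a function of complexity $B$ oscillate by at most $R$ on $E$. Then its gradient is at most $C_nBR/\eta$ outside a subset of $E$ of measure $\eta$.
\end{lemma}

\begin{proof}
For i), almost every value is taken at most $B$ times. For ii), apply this count on coordinate lines and use Chebyshev's inequality.
\end{proof}

\part{The linearized operator}

\section{Regular and singular points}

\subsection{Two quoted results}
The first is Bourgain's separation lemma \cite[Lemma 19.10]{B2}. There is $C_d\ge1$ such that, for $R\ge2$, the lattice $\Z^d$ has a partition into sets of diameter at most $R^{C_d}$, with $|k-k'|+\big||k|^2-|k'|^2\big|>R$ for $k,k'$ in different sets.

The second is Cartan's estimate \cite[Lecture 11]{L}. Let $\psi$ be holomorphic on $|z-z_1|\le12r$ and bounded there by $e^\Sigma|\psi(z_1)|$, with $\Sigma\ge1$. For $t\ge1$ we have $|\psi(z)|\ge e^{-C\Sigma t}|\psi(z_1)|$ on $|z-z_1|\le2r$, outside discs whose radii have sum at most $re^{-t}$.

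\subsection{Scales}
Put $\vartheta=1/(10(dC_d+1))\le1/20$, $N_{p+1}=N_p^\chi$ and $H_p=N_p^\vartheta$. Given an exponent $b$, we choose $A$, then $\chi$, then $N_0$ large. The constants $A,\chi$ are chosen in terms of $d,n,\beta,b$, and any larger $\chi$ will do. The scale $N_0$ depends also on $K,\rr$.
\smallskip

\noindent{\bf Warning}\quad In an exponent of a scale, $C$ depends only on $d,n,\beta,b$, never on $A$ or $\chi$. As a factor it may depend also on $K,\rr$. Nothing depends on $\kappa$ or on the sites.
\smallskip

We are given $\mu(\lambda)$ and, at each level $p$, an approximation $(\omega_p,W_p)(\lambda)$. We require:
\smallskip

\noindent$(A1)$ \emph{Regularity.} $\mu,\omega_p,W_p$ have complexity $N_p^b$. We have $|\mu|\le K\kappa$, $|\omega_p\cdot\ell|\le K\kappa|\ell|$ and $\|W_p-W^c\|_1\le\rr$. The functions $\mu$ and $\omega_{p,i}$ oscillate by at most $K$ on $E$. Consecutive levels satisfy
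\[
|\omega_{p+1}-\omega_p|+\|W_{p+1}-W_p\|_1\le e^{-N_p^{1/5}}.
\]

\noindent$(A2)$ \emph{Non--degeneracy.} $|\nu|\le N_0\big(|\pi(\nu)|+|\nabla_\lambda(\omega_p\cdot\nu)|\big)$ for all $\nu\in\Z^n$.
\smallskip

Let $V_p$ be the Taylor polynomial of $V$ at $W^c$ of degree $N_p$, evaluated at $W_p$, with the entries of range larger than $N_p$ deleted. Then $\|V_p\|_1\le2K$. Let $L_p$ be the operator built with $\omega_p$ and $V_p$. We call a quantity \emph{negligible at level $p$} if it is $O(e^{-N_p^{1/6}})$. On boxes whose size is a fixed power of $N_p$, the later operators differ from $L_p$ by negligible amounts.

\begin{definition}
With $N=N_p$ and $H=H_p$ put
\[
\mathcal R_p(\sigma,k)=\sum_\pm\ \min_{{\rm supp}\,g\subset B_N}\Big(e^{-2H}\|g\|^2+e^{2H^2}\|L_p(\sigma,k)g-\delta_0^\pm\|^2\Big).
\]
The \emph{singular set} is $\cS_p(k)=\{\sigma:\mathcal R_p(\sigma,k)>1\}$. A point $x$ is \emph{$p$--singular} for $(\sigma,k)$ if $\sigma+\omega_p\cdot x\in\cS_p(k+\pi(x))$, and \emph{$p$--regular} otherwise.
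\end{definition}

\noindent$(A3)$ \emph{Measure.} $|\cS_p(k)|\le e^{-\sqrt{H_p}}$ for all $k\in\Z^d$ and $\lambda\in E$.
\smallskip

By the normal equations, $\mathcal R_p$ is a rational function of $(\sigma,\lambda)$ of degree at most $N^C$. Hence $\cS_p(k)$ is a union of at most $N^C$ intervals.

Suppose all entries of $D$ on $B_N$ exceed a large constant. Inverting the restriction of $L_p$ to $B_N$ gives $g$ with $\|g\|_1\le1$ and residual $O(e^{-N^\beta})$. So if $\sigma\in\cS_p(k)$, there is $\nu\in B_N$ with $|D_{\nu,\pm}|\le C$ for one of the signs. Consequently
\begin{equation}\label{loc}
\big||k+\pi(\nu)|^2-|\sigma|/\kappa\big|\le CN,\qquad |k|\le C\big(N+\sqrt{|\sigma|/\kappa}\big).
\end{equation}

\begin{lemma}\label{col}
Let $x$ be $p$--regular for $(\sigma,k)$, $N=N_p$, $H=H_p$. Let $L'=D'+V'$, with $D'$ diagonal and $\|V'\|_\rho\le2K$, differ from $L_p(\sigma,k)$ by a negligible amount on sequences supported in $x+B_N$. For each sign there is $g$ supported in $x+B_N$ with
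\[
\|g\|\le e^H,\qquad \|L'g-\delta_x\|_0\le e^{-H^2/2}.
\]
If $r\ge N^A$ and $w(z)=\exp\rho\big((r+|z-x|)^\beta-r^\beta\big)$, then $\|g\|_w\le e^{2H}$ and $\|L'g-\delta_x\|_w\le e^{-H}$. In particular $g$ is an $(e^{2H},e^{-H})$--column if $|x|\ge N^A$.
\end{lemma}

\begin{proof}
Take the translated minimizer. The first two bounds follow, since $H^2\le N^{1/10}$. On $x+B_{3N}$ we have $w\le2$, as we may assume $A(1-\beta)\ge2$. Outside this set the residual is $V'g$. If $z'$ is in the support of $g$ and $|z-z'|\ge2N$, concavity gives
\[
(r+|z-z'|)^\beta-r^\beta\le|z-z'|^\beta-(1-\beta)N^\beta .
\]
So this part contributes at most $C\|g\|_0e^{-(1-\beta)N^\beta}$. For the last statement take $r=|x|$.
\end{proof}

\section{Measure of the singular set}

In this section $(A1)$ holds at all the levels involved. We use two further conditions on $\lambda$.
\smallskip

\noindent$(D_p)$\quad $|\omega_p\cdot\nu|>e^{-\sqrt{H_p}}$ whenever $\pi(\nu)=0$ and $0<|\nu|\le2N_{p+1}$.
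\smallskip

\noindent$(P_p)$\quad Suppose $\sigma\in\cS_p(k)$, $\sigma'=\sigma+\omega_p\cdot\nu\in\cS_p(k+\pi(\nu))$ and $|\nu|\le2N_{p+2}$. If $|\sigma|\le\kappa N_p^2$ or $\sigma\sigma'<0$, then $|\nu|<N_p^A$.
\smallskip

We call $\sigma$ \emph{resonant} at level $p$, for a given $k$, if there is a \emph{quasi--mode}: a unit vector $h$ supported in $B_{N_p}$ with $\|L_p(\sigma,k)h\|\le e^{-H_p/10}$.

\begin{lemma}\label{gap}
Assume $(A3)$ at level $p$ and $(D_p)$. Put $N=N_{p+1}$, $H=H_{p+1}$. If $\sigma$ is not resonant at level $p+1$, then for each sign there is $g$ with
\begin{equation}\label{strong}
{\rm supp}\,g\subset B_{N/8},\qquad\|g\|\le e^{H/8},\qquad\|L_{p+1}(\sigma,k)g-\delta_0^\pm\|\le e^{-8H^2}.
\end{equation}
In particular $\sigma\notin\cS_{p+1}(k)$.
\end{lemma}

\begin{proof}
Write $L=D+V$ for $L_{p+1}(\sigma,k)$ and put $R=H^5$, so that $R\gg N_p^A$. Let $\cK$ consist of $0$ and of the $p$--singular points of $B_N$ which can be reached from $0$ through such points by steps of length at most $R$.

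By \eqref{loc}, each $x\in\cK\setminus\{0\}$ has a site $k_x$, within $N_p$ of $k+\pi(x)$, such that $|k_x|^2=|\sigma+\omega_p\cdot x|/\kappa+O(N_p)$. Along a chain, both $k_x$ and $|k_x|^2$ change by $O(R)$ at each step. By the separation lemma, $\pi(x)$ takes at most $CR^{dC_d}$ values on $\cK$. Each value is taken at most $N_p^C$ times. Indeed $\cS_p(k+\pi(x))$ consists of $N_p^C$ intervals, and by $(A3)$ and $(D_p)$ each of them accounts for at most one $x$. Therefore
\[
{\rm diam}\,\cK\le CR^{dC_d+1}N_p^C\le N^{3/4}.
\]

Let $\Omega$ be the $R/2$--neighbourhood of $\cK$. There is no quasi--mode supported in $\Omega$. By duality there is $g_0$ with $Lg_0=\delta_0^\pm$ on $\Omega$ and $\|g_0\|\le e^{H/10}$. Then
\[
L(1_\Omega g_0)=\delta_0^\pm+[V,1_\Omega]g_0 .
\]
The commutator is $O(e^{H/10-(R/4)^\beta})$, except at points $z$ with $R/4<{\rm dist}(z,\cK)<3R/4$. For such $z$ all points of $z+B_{R/4}$ are $p$--regular. Apply Lemmas \ref{col} and \ref{neu} on this set, with the weight $\exp(N_p^A+|\cdot-z|)^\beta$. We get $g_z$ with
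\[
\|g_z\|_0\le2e^{2H_p},\qquad \|Lg_z-\delta_z\|_0\le\exp\big(N_p^{A\beta}-(R/4)^\beta\big).
\]
Subtract from $1_\Omega g_0$ the combination of the $g_z$ which cancels the commutator at these points. Since $R^\beta\ge H^{5/2}$, the result satisfies \eqref{strong}.
\end{proof}

\begin{lemma}\label{excl}
Assume $(A3)$ at levels $p-1$ and $p$, and $(D_{p-1})$. Put $N=N_p$, $H=H_p$. There is $E'\subset E$ with $|E\setminus E'|\le1/N$ such that the following holds for all $k,k'$ and all $\psi$ of complexity $B$. The set of $\lambda\in E'$ where
\[
|\nabla\psi|\ge N^{A-2}\quad\text{and}\quad\psi\in\cS_p(k')\cup\big(\cS_p(k')-\cS_p(k)\big)
\]
has measure at most $(BN)^Ce^{-\sqrt H}$.
\end{lemma}

\begin{proof}
By Lemma \ref{alg} ii) we may assume that $\mu$, $\omega_p$ and $W_p$ have derivatives at most $N^C$, the last one in $X_1$. Let $\hat L$ be the restriction of $L_p(\sigma,k)$ to $B_N$. By Cauchy's estimate $\|\nabla_\lambda\hat L\|\le N^C$ for all $k$.

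Fix a coordinate line, with variable $s$. Outside finitely many $s$, the real roots $\sigma$ of $\mathcal R_p=1$ and of $\det\hat L=0$ form at most $N^C$ analytic branches, algebraic of degree at most $N^C$. (If $\mathcal R_p\equiv1$ on the line, then $\cS_p(k)$ is empty there.) We claim that, for a suitable $E'$, each $\sigma\in\cS_p(k)$ lies within $e^{-\sqrt H}$ of a branch whose slope at that point is at most $N^{A-3}$.

Suppose $|\sigma|\le\kappa N^2$. Then $|k|\le CN$ by \eqref{loc}. By $(A3)$, $\sigma$ is within $e^{-\sqrt H}$ of a boundary point of $\cS_p(k)$, which is a root of $\mathcal R_p=1$. At this root some entry of $D$ on $B_N$ is bounded. By the oscillation bound in $(A1)$, the root lies in a set $I_k$ which is independent of $\lambda$ and has measure at most $N^C$. By Lemma \ref{alg} i), the set of $s$ where some branch is in $I_k$ with slope above $N^{A-3}$ has measure at most $N^{C-A}$. We remove these sets for all $|k|\le CN$ and all coordinate lines. This defines $E'$.

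Suppose $\sigma>\kappa N^2$; the negative case is the same. By Lemma \ref{gap}, $\hat L$ has an eigenvalue of modulus at most $e^{-H/10}$. Near $\sigma$ we have $D_{\ell,-}\ge N^2/2$ on $B_N$. So every unit eigenvector $h$ with eigenvalue in $[-1,1]$ satisfies $\langle\J h,h\rangle\ge1/2$. These eigenvalues therefore decrease in $\sigma$ with speed at least $1/2$, and $\det\hat L$ has a root within $2e^{-H/10}$ of $\sigma$. Along its branch we can choose an analytic null vector $h$, by Rellich's theorem. The slope is $\langle\partial_s\hat Lh,h\rangle/\langle\J h,h\rangle=O(N^C)$. This proves the claim.

At a point of the set to be estimated, some partial derivative of $\psi$ is at least $N^{A-2}/(n+1)$ in modulus. On the corresponding line there are branches $\sigma_1,\sigma_2$ such that $\psi-\sigma_1$ or $\psi-\sigma_1+\sigma_2$ has modulus at most $2e^{-\sqrt H}$ and slope at least $1$ in modulus. These functions are algebraic of degree at most $(BN)^C$. Lemma \ref{alg} i) and Fubini's theorem conclude.
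\end{proof}

\begin{proposition}\label{ldt}
Assume $(A3)$ at level $p$, $(D_p)$ and $(P_{p-1})$. Put $N=N_{p+1}$, $H=H_{p+1}$. For every $k$, the resonant $\sigma$ at level $p+1$ have measure at most $e^{-H^{2/3}}$. Hence \eqref{strong} holds outside a set of this measure, and $(A3)$ holds at level $p+1$.
\end{proposition}

\begin{proof}
Write $L(\sigma)=L_{p+1}(\sigma,k)$ and $m=2\#B_N$. For a resonant $\sigma$ let $\cK$ be the set of $(p-1)$--singular points in $B_N$.

\emph{Case 1: the numbers $\sigma+\omega_{p-1}\cdot x$, $x\in\cK$, have the same sign and modulus above $\kappa N_{p-1}^2$.} Let $h$ be a quasi--mode. Pairing $Lh$ with the vectors of Lemma \ref{col} shows that $|h|\le2e^{-H_{p-1}^2/2}$ off $\cK$. On $\cK$ the entries of $D$ for one fixed sign exceed $N_{p-1}^2/2$, so that component of $h$ is $O(N_{p-1}^{-2})$. Hence $|\langle\J h,h\rangle|\ge1/2$.

Quasi--modes $h,h'$ at $\sigma,\sigma'$ satisfy $|\sigma-\sigma'|\,|\langle\J h,h'\rangle|\le2e^{-H/10}$. Suppose $m+1$ values of Case 1 were at mutual distances at least $8me^{-H/10}$. The matrix $\langle\J h_i,h_l\rangle$ would be diagonally dominant, and we would have $m+1$ independent vectors in dimension $m$. So Case 1 has measure at most $16m^2e^{-H/10}$.

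\emph{Case 2: otherwise.} Call the value $\sigma_0$. By $(P_{p-1})$ the set $\cK$ lies in a ball of radius $2N_{p-1}^A$, so $\#\cK\le N_p$. Put $r=e^{-2H_{p-1}}$. By $(A3)$ there is $\sigma_1$ with $|\sigma_1-\sigma_0|\le r$ for which all points of $\cK$ are $p$--regular. For $x\in B_N\setminus\cK$ let $g_x$ be given by Lemma \ref{col} at level $p-1$ and at $\sigma_0$. For $x\in\cK$ take it at level $p$ and at $\sigma_1$.

Let $M(\sigma)$ be the $m\times m$ matrix whose rows are the vectors $L(\sigma)g_x$ restricted to $B_N$. It is affine in $\sigma$. For complex $|\sigma-\sigma_0|\le20r$, the rows off $\cK$ are within $Ce^{-H_{p-1}}$ of those of the identity, and the other rows have norm at most $e^{H_p}$. By Hadamard's inequality, $\det M$ and all its cofactors are at most $e^{H^{1/5}}$. At $\sigma_1$ all rows are close to those of the identity, so $|\det M(\sigma_1)|\ge1/2$.

If $h$ is a quasi--mode at a real $\sigma$, then $(Mh)_x=\langle g_x,Lh\rangle$ is at most $e^{H_p-H/10}$. Cramer's rule gives $|\det M(\sigma)|\le e^{-H/20}$. By Cartan's estimate, the resonant $\sigma$ with $|\sigma-\sigma_0|\le r$ have measure at most $r\exp(-H^{3/4})$.

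At a resonant $\sigma$ some entry of $D$ on $B_N$ is bounded, so the resonant set lies in $m$ intervals of bounded length. Hence $Cm/r$ intervals of the above kind cover Case 2. Adding up proves the estimate, and Lemma \ref{gap} gives the rest.
\end{proof}

\part{The KAM algorithm}

\section{An abstract existence theorem}

\subsection{The Newton step}
Let $\mathfrak F(Z)=DZ+\mathfrak N(Z)$. The unknown $Z$ lies in one or two copies of $X_\rho$ and may have one more scalar component. Here $D$ is diagonal, of arbitrary size, and $\mathfrak N$ is a polynomial of degree at most $B$, bounded by $CK$ on the complex ball of radius $\rr$ about $Z_0$. Assume that $Z_0$, and the coefficients of $D$ and $\mathfrak N$ with indices in $B_B$, have complexity $B$. Let $\Pi$ be the restriction to $B_N$, with $N\le B$ large.

\begin{lemma}\label{newt}
Assume that $d\mathfrak F(Z_0)$ has $(\Gamma,\frac12)$--columns supported in $B_B$ at all $x\in B_N$, with $\Gamma\ge1$. There is $C_n$, depending only on $n$, such that:

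i) There is a matrix $\mathcal G$ of complexity $B^{C_n}$ with $\Pi\,d\mathfrak F(Z_0)\,\mathcal G=\Pi$, such that $\mathcal G$ and $D\mathcal G$ have norm at most $CB^{C_n}\Gamma$ in $X_\rho$.

ii) Let $\|\mathfrak F(Z_0)\|_\rho\le\epsilon$ with $B^{3C_n}\Gamma^2\epsilon\le1$. There is $Z_1$ of complexity $B^{C_n}$ with
\[
\|Z_1-Z_0\|_\rho\le CB^{C_n}\Gamma\epsilon,\qquad\|\mathfrak F(Z_1)\|_{\rho'}\le C2^{-N}+Ce^{-(\rho-\rho')N^\beta}\quad(\rho'<\rho).
\]
\end{lemma}

\begin{proof}
i) By Lemma \ref{neu}, the equation $\Pi\,d\mathfrak F\,g=\delta_x$ has a solution supported in $B_B$ with $\|g\|_\rho+\|Dg\|_\rho\le C\Gamma\|\delta_x\|_\rho$. Among all solutions with this support take the one which minimizes the weighted $\ell^2$ norm of $(g,Dg)$. It solves an invertible linear system of size $O(B^n)$, so it is rational by Cramer's rule. The two norms differ by a factor $O(B^n)$.

ii) Let $\mathfrak Q$ be the Taylor remainder of order two of $\mathfrak N$ at $Z_0$. The equation $\Pi\mathfrak F(Z_0+\mathcal Gy)=0$ reads
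\[
y=\mathcal T(y):=-\Pi\mathfrak F(Z_0)-\Pi\mathfrak Q(\mathcal Gy).
\]
For complex $|z|\le2$, the map $z\mathcal T$ is a contraction of the ball $\|y\|_\rho\le4\epsilon$. Its fixed point $y(z)$ is holomorphic in $z$. The $i$--th Taylor coefficient of $y(z)$ is a homogeneous polynomial of degree $i$ in the coefficients of $\mathcal T$. Let $y$ be the sum of the coefficients with $i\le N$, and $Z_1=Z_0+\mathcal Gy$. The complexity is polynomial in $B$, and $\|\Pi\mathfrak F(Z_1)\|_\rho\le C2^{-N}$. Finally $\|\mathfrak F(Z_1)\|_\rho\le C$ by the bound on $D\mathcal G$, and this controls the part outside $B_N$ in $X_{\rho'}$.
\end{proof}

We apply the lemma to $F$ after replacing $\cN$ by its Taylor polynomial of degree $N$ at $W^c$. This costs $O(2^{-N})$.

\subsection{Iteration}
Given $b\ge2$, put $b'=C_nb$ and choose $A,\chi,N_0$ for the exponent $b'$. Let $1+2/N_0\le\rho\le2$. Assume that levels $0,1,2$ satisfy $(A1)$--$(A3)$ with exponent $b$. Assume also that we have a \emph{seed} $(\omega_3,W_*)$ which satisfies $(A1)$ and $(A2)$ as a level $3$ approximation, with a factor $\frac12$ to spare in the bounds on $W_*-W_2$, $\omega_3-\omega_2$ and $\|W_*-W^c\|_\rho$. Our last hypothesis is:
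\smallskip

\noindent$(A4)$ \emph{Smallness.} At every $x\in B_{N_3^A}$ the operator $dF(W_*)$ has a $(\Gamma,\frac18)$--column supported in $B_{2|x|+N_3^b}$, where
\[
1\le\Gamma\le e^{H_3},\qquad\Gamma^3\|F(W_*)\|_\rho\le e^{-N_2^{1/4}}.
\]

\begin{theorem}\label{kam}
Under these hypotheses there is $E_\infty\subset E$ with $|E\setminus E_\infty|\le N_0^{-1/2}$ on which \eqref{F}, with $\omega=\omega_3$, has a solution $W\in X_{\rho'}$, $\rho'=\rho-1/N_0$. Moreover:

i) $\|W-W_*\|_{\rho'}\le N_3^C\Gamma\|F(W_*)\|_\rho+e^{-N_3^{1/5}}$.

ii) For $p\ge3$ there is $W_p$ of complexity $N_p^{b'}$ with $\|W-W_p\|_{\rho'}\le e^{-N_p^{1/4}/2}$, for which the conclusions of Proposition \ref{ldt} hold at level $p$.

iii) For $1\le\rho_2<\rho_1\le\rho'$ the operator $dF(W)$ has a right inverse $X_{\rho_1}\to X_{\rho_2}$, bounded uniformly on $E_\infty$. Its norm is at most $2\Gamma$ if $\rho_1-\rho_2\ge1/N_0$.
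\end{theorem}

\begin{proof}
We keep $\omega_p=\omega_3$ for $p\ge3$. Once $(A3)$ is known at level $p$, we remove the parameters which violate one of the following conditions:

(a) $(D_p)$;

(b) $(P_p)$, if $p\ge1$;

(c) all $x$ with $N_p^A\le|x|\le N_{p+1}^A$ are $p$--regular for $(0,0)$, if $p\ge3$.

We estimate the measure removed. In (a), $(A2)$ gives $|\nabla(\omega_p\cdot\nu)|\ge1/N_0$, and Lemma \ref{alg} i) applies. If (b) fails for $(k,\nu)$, then $|\sigma|,|\sigma'|\le\kappa(N_p^2+K|\nu|)$. So \eqref{loc} gives
\[
|k|+|\pi(\nu)|\le C\big(N_p+|\nu|^{1/2}\big).
\]
If (c) fails at $x=\nu$, the same bound holds for $|\pi(\nu)|$. In both cases $|\nu|\ge N_p^A$, and $(A2)$ yields $|\nabla(\omega_p\cdot\nu)|\ge N_p^{A-2}$. Thus Lemma \ref{excl} applies to $\psi=\omega_p\cdot\nu$. There are at most $N_{p+2}^C$ pairs $(k,\nu)$, so the total measure removed at level $p$ is at most $2/N_p$.

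Lemma \ref{newt} with $N=N_3$ and $B=3N_3^b$ turns $W_*$ into $W_3$; we enlarge $C_n$ to absorb the factor $3$. The error is at most $e^{-N_3^{1/4}}$ after decreasing $\rho$ by $N_3^{-1/4}$, because $\beta>1/2$. Proposition \ref{ldt} gives $(A3)$ at level $3$.

Suppose $W_p$ is constructed, with error $e^{-N_p^{1/4}}$, and (a)--(c) hold up to level $p$. The columns of $(A4)$ are $(\Gamma,\frac12)$--columns of $dF(W_p)$, since $\Gamma\|W_p-W_*\|$ is small in the current norm. For $3\le q\le p$, condition (c) and Lemma \ref{col} give $(2e^{2H_q},\frac12)$--columns on $N_q^A\le|x|\le N_{q+1}^A$. Apply Lemma \ref{newt} with $N=N_{p+1}$ and $B=N_{p+1}^2$, and decrease $\rho$ by $N_{p+1}^{-1/4}$. We obtain $W_{p+1}$ of complexity $N_{p+1}^{b'}$, with error $e^{-N_{p+1}^{1/4}}$, at distance at most $\frac12e^{-N_p^{1/4}/2}$ from $W_p$. Proposition \ref{ldt} gives $(A3)$ at level $p+1$, and the induction continues.

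The limit $W$ satisfies i) and ii), and $dF(W)$ has the above columns at all $x$. Lemma \ref{neu} with $\Omega=\Z^n$ gives iii), since the bound $2e^{2H_q}$ for $|x|\ge N_q^A$ is absorbed by the factor $e^{-(\rho_1-\rho_2)|x|^\beta}$.
\end{proof}

\part{The NLS}

\section{The first family of tori}

\subsection{Regular families}
In the original coordinates we denote the unknown by $U$. Put $f_1=(sf)'$ and $f_2=\frac12(sf_1')'$. Since $\partial_u\partial_{\bar u}g(|u|^2)=(sg')'(|u|^2)$, for $|\zeta|=1$ we have the following means over $\theta\in\T$:
\begin{equation}\label{mean}
\begin{aligned}
\int\mathcal F(|u+\alpha\zeta e^{\ii\theta}|^2)&=\big(\mathcal F+\alpha^2f_1+\tfrac12\alpha^4f_2\big)(|u|^2)+O(\alpha^6),\\
\int f_1(|u+\alpha\zeta e^{\ii\theta}|^2)&=\big(f_1+2\alpha^2f_2\big)(|u|^2)+O(\alpha^4).
\end{aligned}
\end{equation}
Note that $\cN(U)$ and $w(U):=f_1'(|U|^2)U$ are half the gradients of $\int\mathcal F(|U|^2)$ and $\int f_1(|U|^2)$. For a solution $U$ define
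\[
\fa=\int f_2(|U|^2),\qquad\fm=2\langle w,dF(U)^{-1}w\rangle .
\]
Since $dF$ is symmetric, $\fm$ does not depend on the choice of right inverse. For small $U$ the number $\fa$ is close to $\sg$.

\begin{definition}
A \emph{regular family} consists of a compact $E\subset[0,1]^{n+1}$ of positive measure, a rational map $(\mu,\omega)$ without poles on $E$ whose Jacobian is not identically zero, and solutions $U(\lambda)\in X_\rho$ of \eqref{F} in the original coordinates, with $1<\rho\le2$. We require $\|U\|_\rho<\rr/2$, $|\mu|\le\frac12$ and $|\omega_i-|j_i|^2|\le1$, where $\rr$ is small in terms of $f$. We also require, for some $b$ and some sequence of scales:

$(F1)$ For large $p$ there is $U_p$ of complexity $N_p^b$ with $\|U-U_p\|_\rho\le e^{-2N_p^{1/5}}$, such that $(\omega,U_p)$ satisfies $(A3)$.

$(F2)$ $dF(U)$ has a uniformly bounded right inverse $X_{\rho_1}\to X_{\rho_2}$ whenever $1\le\rho_2<\rho_1\le\rho$.

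$(F3)$ \emph{Twist:} $\fm\ne2\fa$ and $\fa/(2\fa-\fm)\notin\Z$.
\end{definition}

By passing to a subsequence of the scales we may replace $\chi$ by any of its powers.

\subsection{Solving the normal form equation}
Consider \eqref{model}, given by Proposition \ref{nf} or by Remark \ref{gen}, so that $\kappa=\e^{-2}$. Let the radii $r=r(\lambda)$ range in a cube so small that $W^0=\sum r_i\delta_{e_i}$ stays within $\rr/2$ of $W^c$ in $X_2$. Put $\xi_{j_i}=\e^2(\varrho_i+r_i^2)$.

\begin{proposition}\label{first}
Let $\eta>0$. If $\iota$ and then $\e$ are small, there is a regular family with $|E|\ge1-\eta$, $\rho\ge3/2$ and $\|U\|_\rho=O(\e)$, whose solutions satisfy \eqref{shape}.
\end{proposition}

\begin{proof}
Let $\mathsf A_{ii}=1$ and $\mathsf A_{il}=2q_{j_ij_l}$. This matrix is the identity modulo $2$, so it is invertible over $\Z_{(2)}$. Put
\[
\hat\omega_i=\Lambda_{j_i}+\sg\sum_l\mathsf A_{il}r_l^2,\qquad\mu=\hat\omega_0,\qquad\omega_i=\hat\omega_i-\hat\omega_0 .
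\]
Take $(\omega,W^0)$ at levels $0,1,2$ and as the seed. Then $(A1)$ and $(A2)$ hold for large $N_0$, and $\|F(W^0)\|_2=O(\iota)$.

\emph{The blocks.} For $P=0$ the operator $L(\sigma,k)$ is a direct sum of blocks of bounded size and diameter. The \emph{tangential} blocks are $\{(\nu\pm e_i,\pm)\}_i$ with $k+\pi(\nu)=0$. The other, \emph{normal}, blocks are single points in the case of Proposition \ref{nf}, and are given by Remark \ref{gen} in the generic case. Each block has the form $(c-\sigma)\J+O(1)$ with $c$ real; in the generic case this is because $Q_0$ commutes with $\sum|k|^2|v_k|^2$. So the inverse of a block is $O(1+|\det|^{-1})$.

We use the standard fact that, for a polynomial of bounded degree with one coefficient bounded below, the set where it is smaller than $t$ in a fixed cube has measure $O(t^{c_0})$, with $c_0>0$. The determinant of a block is monic in $\sigma$ up to sign. Hence the blocks at $0$ have inverses bounded by $e^{H_p/2}$ outside a set of $\sigma$ of measure $O(e^{-c_0H_p/3})$. This gives $(A3)$ for $p\le2$ when $\iota\le e^{-N_3}$.

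Now let $\sigma=0$ and $k=0$, and regard the determinants as polynomials in $r$. In a normal block the off--diagonal entries are even multiples of $r_ir_l$. The diagonal entry at $(\ell,\pm)$ is a constant plus a quadratic form congruent modulo $2$ to
\[
r_0^2+\sum_{i\ge1}\ell_i(r_i^2-r_0^2).
\]
The coefficients of this form add up to $1$, so it is not zero modulo $2$. Therefore the top degree part of the determinant is not zero modulo $2$. Its coefficients have a fixed common denominator, so one of them is bounded below.

A tangential block is $-(\omega\cdot\nu)\J+\sg\begin{pmatrix}\mathsf B&\mathsf B\\ \mathsf B&\mathsf B\end{pmatrix}$ with $\mathsf B_{il}=r_i\mathsf A_{il}r_l$. Its determinant is $\pm(\omega\cdot\nu)^{2n+2}$, which has a coefficient bounded below if $\nu\ne0$. For $\nu=0$, the operator $dF$ acts on the span of the $\delta_{e_i}$ as the invertible matrix $2\sg\mathsf B$.

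So, outside a set of $\lambda$ whose measure tends to $0$ as $N_0\to\infty$, we get columns on $B_{N_3^A}$ with $\Gamma=e^{H_3}$. Thus $(A4)$ holds for $\iota\le e^{-N_3}$. We fix $N_0$ large, then $\iota$ and the $\varrho_i$, then $\e$. Theorem \ref{kam} gives $W$ with $\|W-W^0\|_{\rho'}\le2e^{-N_3^{1/5}}$.

\emph{Back to the original coordinates.} Put $U=\Phi(W)$ and multiply the frequencies by $\e^2$. Then $\|U\|_{\rho'}=O(\e)$, and \eqref{shape} follows from the form of $\Phi$. The map $d\Phi$ conjugates the linearized equations, that is
\begin{equation}\label{conj}
L_U(\e^2\sigma,k)\,d\Phi=\e^2\,\J\,d\Phi\,\J\,L_W(\sigma,k).
\end{equation}
This gives $(F2)$, with norm $O(\e^{-2})$ for fixed $\rho_1,\rho_2$, since $d\Phi=O(\e)$ and $d\Phi^{-1}=O(\e^{-1})$.

For $(F1)$ let $U_p$ be the Taylor polynomial of $\Phi$ of degree $N=N_p$ at $W^c$, evaluated at $W_p$ and restricted to $B_N$. Decrease $\rho'$ slightly. Outside a set of $\sigma$ of measure $N^Ce^{-H_p^{2/3}}$, the translates of \eqref{strong} hold at all points of $B_{N/4}$. We then solve $L_Wh=\e^{-2}\J\,d\Phi^{-1}\J\delta_0^\pm$ up to $O(e^{-7H_p^2})$, with $h$ supported in $B_{N/2}$ and $\|h\|\le e^{H_p/4}$. Take $g=1_{B_N}d\Phi\,h$. The commutator of $V$ with the cut--off is negligible, so \eqref{conj} gives $\mathcal R_p\le1$ for large $p$.

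It remains to check $(F3)$. We have $\fa=\sg+O(\e^2)$ and $w=2\sg U+O(\e^3)$, so $\fm=8\langle U,dF(U)^{-1}U\rangle+O(\e^2)$. Invariance under phase rotations gives $d\Phi\,\J(W,\check W)=\J(U,\check U)$. By \eqref{conj}, if $dF(W)h=W$ then $dF(U)\,d\Phi h=\e^2U$. The formula for the mass gives $\langle U,d\Phi h\rangle=\e^2\langle W,h\rangle$. Hence
\[
\langle U,dF(U)^{-1}U\rangle=\langle W,dF(W)^{-1}W\rangle .
\]
Solving $2\sg\mathsf Bh=r$ and using Theorem \ref{kam} iii), we see that the right side is $\frac12\sg\,q$ up to an error which tends to $0$ as $N_0\to\infty$. Here $q\in\Z_{(2)}$ is the sum of the entries of $\mathsf A^{-1}$. So $\fa/(2\fa-\fm)$ is as close as we wish to $1/(2-4q)$. This is not an integer, because $2-4q$ is twice an odd element. We finish by passing to a compact subset of parameters.
\end{proof}

\section{Adding a site}

We write the points of $\Z^{n+1}$ as $(\ell,m)$ and call $m$ the \emph{layer}. Sequences on $\Z^n$ are placed on layer $0$.

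\begin{proposition}\label{add}
Let a regular family and $\eta>0$ be given. There are a site $j$ and a regular family $U'$ on $\Z^{n+1}$, with parameter set $E'\subset E\times[0,1]$ and frequencies $(\mu,\omega,\varpi)$, such that
\[
|E'|\ge|E|-\eta,\qquad\rho'\ge\rho-\eta,\qquad\|U'-U\|_{\rho'}\le\eta .
\]
The norm of $U'$ on layer $1$ is bounded below on $E'$ by a positive constant.
\end{proposition}

\begin{proof}
We shall decrease $\rho$ a bounded number of times by a fixed small amount, without changing notation. After removing a small part of $E$ and enlarging $K$, we have
\begin{equation}\label{dio}
|\ell|\le K|\nabla(\omega\cdot\ell)|,\qquad|\omega\cdot\ell|\ge K^{-1}|\ell|^{-n}\quad(\ell\ne0),
\end{equation}
and $(F3)$ holds uniformly. In particular $\fa-\fm$ is bounded away from $0$. We may assume that $\chi$ is large enough for Part 2.

Let $M$ be a large scale of the family; $o(1)$ refers to $M\to\infty$. Let $T=\lceil M^{A_1}\rceil$ with $A_1$ large in terms of $d,n,\beta,b,A$. Put
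\[
Y=T^{2n+8},\qquad j=Y\big(1,7T,\dots,(7T)^{d-1}\big).
\]
Then $|j\cdot q|\ge Y$ for all $q\in\Z^d$ with $0<|q|\le3T$.

On $\Z^{n+1}$, with a new frequency $\varpi$, the operator $dF(U)$ splits. On layer $0$ it is the old $dF(U)$. On the pair of layers $\pm m$ it is $\cL_m=L(m\varpi,mj)$, acting on $(h(\ell,m),h(-\ell,-m))$. Until Step 3 we use the norms of the old lattice on each layer.
\smallskip

\emph{Step 1. The new linear mode.} Write $\varpi=|j|^2-\mu+\gamma$ with $|\gamma|\le\frac12$. On $B_{3T}$ the diagonal entries of $\cL_1$ are at least $Y$ in modulus, except on $\mathcal P=\ker\pi\times\{+\}$. The restriction of $\cL_1$ to $\mathcal P$ is $-\omega\cdot\ell-\gamma+c\,*$, where $c$ is the part of $f_1(|U|^2)$ with frequencies in $\ker\pi$. Put
\[
\zeta^0=\exp\sum_{\ell\in\ker\pi\setminus0}\frac{c_\ell}{\omega\cdot\ell}\,e^{\ii\ell\cdot\theta}.
\]
Since $c$ is even, $|\zeta^0|=1$. By \eqref{dio}, $\zeta^0$ and its inverse are bounded in $X_\rho$. For $\gamma=c_0$ the restriction of $\cL_1$ to $\mathcal P$ equals $\zeta^0(-\omega\cdot\ell)(\zeta^0)^{-1}$.

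We want to solve $\cL_1\zeta=0$ for $(\zeta,\gamma)$. The derivative of this equation is
\[
\mathcal B(h,\gamma')=\cL_1h-\gamma'\J\zeta .
\]
For $T'=M$ and for $T'=T$, we claim that at $(\zeta^0,c_0)$ it has $(T'^{\,n+1},o(1))$--columns on $B_{T'}$, supported in $B_{3T'}$. At a point off $\mathcal P$, divide by the diagonal entry. At $x\in\mathcal P$, first solve the equation restricted to $\mathcal P$: divide $(\zeta^0)^{-1}\delta_x$ by $-\omega\cdot\ell$, let $\gamma'$ absorb its mean, and multiply by $\zeta^0$. By \eqref{dio} the result is $O(T'^{\,n})$. Restrict it to $B_{2T'}$, and cancel its image on $B_{3T'}\setminus\mathcal P$ by dividing by the diagonal. The residual is $O(T'^{\,n}/Y+e^{-c'T'^\beta})$, with $c'>0$.

Correct $\zeta^0$ off $\mathcal P$ in the same way. Replace $U$ by its approximation at scale $M$, and truncate all series at order $M$. We get a pair of complexity $M^C$ with error $O(1/Y)$. Lemma \ref{newt} with $N=M$ gives $(\zeta_*,\gamma_*)$ of complexity $M^C$, with error $O(e^{-2M^{1/5}})$ and
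\begin{equation}\label{zeta}
\|\zeta_*-\zeta^0\|_\rho+|\gamma_*-c_0|\le M^C/Y .
\end{equation}
Here $C$ does not depend on $A_1$. So the columns on $B_T$ remain valid at $(\zeta_*,\gamma_*)$. Let $\varpi_*$ be the corresponding frequency. By Lemma \ref{alg} ii) we may assume $|\nabla\varpi_*|\le M^C\ll T$.
\smallskip

\emph{Step 2. Columns on all layers.} Choose new scales $N_0,N_1,\dots$ among the old ones, with $N_0\ge|j|^3$. Their ratio of exponents is a power of $\chi$, large enough for Theorem \ref{kam} in dimension $n+1$ with a complexity exponent depending only on $n,b$. Each of $N_0,\dots,N_4$ is a fixed power of $M$. Let $0\le m\le N_4$ and $\ell\in B_{N_4}$.

If $|\ell|>T\max(1,m)$, then $\psi=m\varpi_*+\omega\cdot\ell$ satisfies
\[
|\nabla\psi|\ge|\ell|/K-mM^C\ge M^{A-2}.
\]
Apply Lemma \ref{excl} to the old family at scale $M$; condition $(D)$ follows from \eqref{dio}. Outside a set of measure $o(1)$, all these $\ell$ are regular at scale $M$ for $(m\varpi_*,mj)$. Lemma \ref{col} gives $(e^{2M^\vartheta},o(1))$--columns.

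Now let $|\ell|\le T\max(1,m)$. If $m\ge2$, the diagonal entries are at least $|j|^2/2$, because $|mj+\pi(\ell)|^2\approx m^2|j|^2$ while $m\varpi\approx m|j|^2$. So we divide by them. If $m=1$ we use Step 1. If $m=0$ we use $(F2)$ and restrict to $B_{T^2}$, which gives $(e^T,o(1))$--columns.

The columns with $m\ge1$ survive changes of $\zeta,\varpi,U$ which are negligible at scale $M$.
\smallskip

\emph{Step 3. The first three levels.} Let $U_p$ be the old approximation at the new scale $N_p$. Apply Lemma \ref{newt} to $\cL_1\zeta=0$ successively with $N=N_0,\dots,N_3$, each time with the potential $V_p$ of $U_p$. We get $(\zeta_p,\varpi_p)$ of complexity $N_p^C$, with error $O(e^{-2N_p^{1/5}})$. Consecutive pairs differ by at most $e^{-\frac32N_p^{1/5}}$, and all differ from $(\zeta_*,\varpi_*)$ by amounts negligible at scale $M$.

For $p\le2$ take $((\omega,\varpi_p),U_p)$ as level $p$ on $\Z^{n+1}$. Condition $(A1)$ holds with a constant independent of $j$, since the norm $|(\ell,m)|=|\ell|+|j|^2|m|$ gives weight $|j|^2$ to $m$. Condition $(A3)$ is inherited from the old family, because in the definition of $\mathcal R_p$ we may take $g$ on layer $0$.

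By Lemma \ref{alg} ii), $|\nabla\varpi_p|\le M^C$ outside a set of measure $o(1)$. For $\nu=(\ell,m)$ we have
\[
|\nabla(\omega\cdot\ell+m\varpi_p)|\ge|\ell|/K-|m|M^C,\qquad|\pi(\ell)+mj|\ge|m||j|-|\ell| .
\]
As $KM^C\le|j|/2$, these inequalities give $(A2)$ with the constant $4K|j|\le N_0$.
\smallskip

\emph{Step 4. The seed.} Let $\alpha=e^{-N_2}(1+\lambda')$, where $\lambda'\in[0,1]$ is the new parameter. From now on the constants in $O(\alpha^i)$ may be as large as $e^{CN_0}$. This covers the columns of Step 2 and the new weights on boundedly many layers. We omit terms negligible at scale $N_3$, which are smaller than any fixed power of $\alpha$.

Place $\zeta=\zeta_3$ on the layers $\pm1$. Let $\mathbf m$ be multiplication by $m$, and let $\mathcal D$ be $dF(U)$ on $\Z^{n+1}$ with frequency $\varpi_3$. We look for
\[
U^\natural=U_3+\alpha\zeta+\sum_{i=2}^9\alpha^iU^{(i)},\qquad\varpi^\natural=\varpi_3+\sum_{i=2,4,6,8}\alpha^i\varpi^{(i)},
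\]
with $U^{(i)}$ on the layers $|m|\le i$, $m\equiv i$ modulo $2$. The equation at order $\alpha^i$ is
\[
\mathcal DU^{(i)}-\varpi^{(i-1)}\mathbf m\zeta=\text{known terms},
\]
where the second term is absent for even $i$. We solve it on $|\ell|\le N_3$, layer by layer, by Lemma \ref{newt} i), using $\mathcal B$ on the layers $\pm1$. The result has complexity $N_3^C$, and $F(U^\natural)=O(\alpha^{10})$.

We compute $\tau=\varpi^{(2)}$. Put $s=\frac12d^2\cN(\zeta,\zeta)=s_0+s_2$, split into layer $0$ and layers $\pm2$. Then $\mathcal DU^{(2)}=-s$. Pair the equation at order $\alpha^3$ with $\zeta$, and use $\mathcal D\zeta=0$ and the symmetry of $d^2\cN$:
\[
\tau\langle\zeta,\mathbf m\zeta\rangle=\tfrac16\langle\zeta,d^3\cN(\zeta,\zeta,\zeta)\rangle+2\langle s,U^{(2)}\rangle .
\]
By \eqref{zeta} and \eqref{mean} we have $\langle\zeta,\mathbf m\zeta\rangle=1+o(1)$, the first term on the right is $\fa+o(1)$, and $s_0=w+o(1)$. By $(F2)$, $2\langle s_0,U^{(2)}\rangle=-\fm+o(1)$. By Step 2 and Lemma \ref{neu}, the equation $\cL_2h=s_2$ has a solution, up to a negligible error, with
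\[
\|h\|_0\le C\big(|j|^{-2}+e^{2M^\vartheta-T^\beta}\big).
\]
So $\langle s_2,U^{(2)}\rangle=-\langle h,s_2\rangle=o(1)$. We conclude that
\[
\tau=\fa-\fm+o(1),
\]
which is bounded away from zero.
\smallskip

\emph{Step 5. The new family.} Put $v=\partial U^\natural/\partial(\alpha^2)=\zeta/(2\alpha)+U^{(2)}+O(\alpha)$. Differentiating the equation gives
\begin{equation}\label{v}
dF(U^\natural)v=\tau\alpha\,\mathbf m\zeta+O(\alpha^2).
\end{equation}
For $x\in B_{N_3^A}\subset\Z^{n+1}$, Step 2 gives $(h,\gamma')$ with $\mathcal Dh-\gamma'\mathbf m\zeta=\delta_x+o(1)$, where $\gamma'=0$ off the layers $\pm1$. These bounds hold in the new norms $\|\cdot\|_{\rho,x}$, since by concavity adding $|j|^2|m|$ to both $|z|$ and $|x|$ does not increase $(|z|^\beta-|x|^\beta)_+$. By \eqref{v},
\[
g_x=h-\gamma'v/(\tau\alpha)
\]
is a $(\Gamma,\frac18)$--column of $dF(U^\natural)$ with $\Gamma=O(\alpha^{-2})\le e^{H_3}$. Moreover $\Gamma^3F(U^\natural)=O(\alpha^4)$, so $(A4)$ holds. The seed $((\omega,\varpi^\natural),U^\natural)$ satisfies $(A1)$ and $(A2)$ as in Step 3.

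Theorem \ref{kam} gives solutions $U'=U^\natural+O(\alpha^7)$ with frequency $\varpi=\varpi^\natural$, outside a set of measure $o(1)$. They satisfy $(F1)$ and $(F2)$, and have norm at least $\alpha/2$ on layer $1$. The new Jacobian is the old one times $\partial\varpi^\natural/\partial\lambda'\ne0$.
\smallskip

\emph{Step 6. The new twist.} Clearly $\fa'=\fa+o(1)$, and $w'=w+\alpha\,dw(\zeta)+O(\alpha^2)$. Let $h_0=dF(U)^{-1}w$. Using $\mathcal B$, solve for $(h_1,\hat c)$ the equation
\[
\mathcal Dh_1+\hat c\,\tau\,\mathbf m\zeta=dw(\zeta)-d^2\cN(\zeta,h_0).
\]
By \eqref{mean}, $\langle\zeta,dw(\zeta)\rangle=2\fa+o(1)$. So pairing with $\zeta$ gives $\hat c\,\tau=2\fa-\fm+o(1)$. By \eqref{v}, the vector $h=h_0+\alpha h_1+\hat cv$ satisfies $dF(U')h=w'+O(\alpha^2)$. Now $h=O(\alpha^{-1})$, and the right inverse of $dF(U')$ is $O(\alpha^{-2})$. By symmetry it follows that $\fm'=2\langle w',h\rangle+O(\alpha)$. Hence
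\[
\fm'=\fm+\hat c\,\big(2\langle w,U^{(2)}\rangle+\langle dw(\zeta),\zeta\rangle\big)+O(\alpha)=\fm+\frac{(2\fa-\fm)^2}{\fa-\fm}+o(1).
\]
This is equivalent to
\[
\frac{\fa'}{2\fa'-\fm'}=\frac{\fa}{2\fa-\fm}-1+o(1),
\]
so $(F3)$ holds for large $M$. Finally we pass to a compact subset of parameters.
\end{proof}

\section{Proof of the main theorem}

\subsection{Regularity}
Let $U$ solve \eqref{F} in the original coordinates, with finitely or infinitely many sites, with $\|U\|_1$ small, $|\mu|\le1$ and $|\omega\cdot\ell|\le2|\ell|$. The solution is then Gevrey of order $1/\beta$ in $t$. For $0\le a\le\frac12$ and $R>0$ put
\[
y(a)=\sum_\ell|U_\ell|e^{a\min(|\pi(\ell)|,R)} .
\]
Where $|\pi(\ell)|^2\le2|\ell|+2$, this weight is at most $e^{|\ell|^\beta}$. Elsewhere the divisor in \eqref{F} is at least $1$, so $|U_\ell|\le|\cN(U)_\ell|$. The weight is submultiplicative, hence $y\le\|U\|_1+Cy^3$ as long as $y$ is small. By continuity in $a$ we get $y(\frac12)\le2\|U\|_1$ for every $R$. So the solution is analytic in $\varphi$ on a strip of width $\frac12$. By interpolation, solutions which are close in $X_0$ have tori which are close in the norm $\sum|u_k|e^{|k|/4}$.

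\subsection{Finite dimensional tori}
Proposition \ref{first} gives part i) of Theorem \ref{main}, with $\mathfrak K$ the range of $(\varrho_i+r_i^2)_i$. Since the Jacobian of the frequency map is non--zero almost everywhere, the frequencies together with $1$ are rationally independent for almost every parameter. This property is preserved when we undo the Galilean transformation. If $S$ is generic, then $\varrho_i=0$ and $r$ is arbitrary, so we can treat any box by cutting it into finitely many small ones.

\subsection{Infinite dimensional tori}
Fix a small $\eta'>0$ and apply Proposition \ref{add} repeatedly. Choose the tolerances with sum at most $\eta'$. Choose them also so small that the sum of those after a given step is less than half the lower bound on the layer added at that step, and that the same holds for the coefficients $U_{e_i}$ of the first family. These coefficients are bounded below, as one sees by averaging \eqref{shape} against $e^{-\ii\omega_jt}$.

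The parameters which survive all steps form a compact subset of $E\times[0,1]^\N$ of product measure at least $|E|-\eta'$. For almost all of them the frequencies $1,\mu,\omega_1,\omega_2,\dots$ are rationally independent. A frequency never changes once it is introduced, and the solutions converge in $X_1$. So the limit $U^\infty$ solves \eqref{F} with infinitely many sites, and $\|U^\infty-U\|_1\le\eta'$. The map
\[
\Psi(\theta_0,\theta)=e^{\ii\theta_0}\sum_\ell U^\infty_\ell e^{\ii(\ell\cdot\theta+\pi(\ell)\cdot\varphi)}
\]
is continuous on $\T\times\T^\N$ and sends the linear flow to the flow of \eqref{nls}.

It is also injective. If two points have the same image, they generate the same solution, by uniqueness in $\ell^1$. The frequencies $\mu+\omega\cdot\ell$ are distinct, so $e^{\ii(\theta_0+\ell\cdot\theta)}$ takes the same value at the two points for every $\ell$ in the support of $U^\infty$. This support contains $0,e_1,\dots,e_n$. For each $i>n$ it contains a vector whose last non--zero coordinate is $\ell_i=1$. Hence the two points coincide, and $\Psi$ is a homeomorphism onto its image.

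Thus, outside a set of $\lambda\in E$ of measure at most $\eta'$, there is such a torus with $\|U^\infty-U\|_1\le\eta'$. Take a summable sequence of values of $\eta'$. By the Borel--Cantelli lemma, part ii) holds for almost every $\lambda\in E$. Passing to a compact subset completes the proof of Theorem \ref{main}.\qed

\begin{remark}\label{sharp}
Suppose that $S$ contains three vertices of a rectangle but not the fourth vertex $k$, and fix a box $\mathfrak K$. Then \eqref{shape} has no solution with $\xi\in\e^2\mathfrak K$ once $\eta$ and $\e$ are small. Otherwise take a sequence of such solutions with $\eta,\e\to0$. Make the Birkhoff step, rescale, and remove the linear flow. A subsequence converges, on a short interval of the time $\e^2t$, to a solution of the Hamiltonian $\sg Q_0$ whose initial datum is positive on $S$ and zero elsewhere. For this solution $\dot v_k(0)$ is $\ii\sg$ times a non--empty sum of positive terms. But \eqref{shape} forces $v_k\equiv0$ in the limit. So for such $S$ the box in Theorem \ref{main} has to depend on $\eta$.
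\end{remark}

\end{document}
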